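\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{condition}[equation]{Condition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dv}{\operatorname{div}}
\providecommand{\abs}[1]{\lvert#1\rvert}
\providecommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\vec}[1]{\boldsymbol{#1}}

\begin{document}
\title[Regular points and elliptic measure]{Regular points and elliptic measure for non-divergence form equations in arbitrary open sets}
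\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dong, Kim, and Kim proved that a non-divergence form operator $L$ whose principal matrix $\mathbf A$ has Dini mean oscillation has the same regular boundary points as the Laplacian. We obtain a stronger conclusion from a weaker hypothesis. In every bounded open subset of $\mathbb R^d$, $d\ge2$, the elliptic measures of $L$ and $\operatorname{div}(\mathbf AD\,\cdot\,)$ are mutually absolutely continuous. The density and its reciprocal are bounded in every $L^p$, $p<\infty$, uniformly over all poles and all open subsets of a fixed ball, and the density tends to $1$ as the pole approaches a regular point. In the plane, the same holds for $L$ and the Laplacian after one $C^1$ change of variables, independent of the open set. The bounds fail for $p=\infty$, even for smooth coefficients.
\end{abstract}
\maketitle

\section{Introduction}

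Let $d\ge2$. We study the uniformly elliptic operator
\[
Lu=a^{ij}D_{ij}u+b^iD_iu+cu,
\]
where $\bA=(a^{ij})$ is symmetric, $\vec b\in L^{p_0}$ and $c\in L^{p_0/2}$ for some $p_0>d$, and $c\le0$. In a bounded open set $\Omega\subset\bR^d$, the Perron solution of $Lu=0$ with boundary data $f$ is $\int f\,d\omega^x_\Omega$, where $\omega^x_\Omega$ is the elliptic measure. A point $x_0\in\partial\Omega$ is regular when $\omega^x_\Omega$ converges weakly to $\delta_{x_0}$ as $x\to x_0$. We write $\sigma^x_\Omega$ for the elliptic measure of
\[
L_0u=D_i(a^{ij}D_ju).
\]

By the theorem of Littman, Stampacchia, and Weinberger \cite{LSW}, $L_0$ and the Laplacian always have the same regular points. For $L$, this is due to Herv\'e \cite{Herve} when $\bA$ is H\"older continuous and to Krylov \cite{Krylov67} when it is Dini continuous. It can fail for continuous $\bA$ \cite{Miller,KY}, although there is still a Wiener test adapted to the operator \cite{Bauman}. Dong, Kim, and Kim proved the equivalence under Dini mean oscillation, for $d\ge3$ in \cite{DKK25} and for $d=2$ in \cite{DKK2}. A parabolic counterpart appears in \cite{JKL}.

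These elliptic results decide whether $\omega^x_\Omega$ concentrates near $x_0$. They do not compare how the two measures are distributed, so they do not relate the solutions at a point where $f$ is discontinuous. Comparisons of elliptic measures are known under geometric hypotheses. Ancona \cite{Ancona} gave Dini-type criteria in Lipschitz and certain H\"older-type domains. The perturbation theory of Fefferman, Kenig, and Pipher \cite{FKP} for divergence form operators has been extended to uniform domains with the capacity density condition \cite{AHMT} and to open sets with Ahlfors regular boundary \cite{CHM}. If $\bA$ is Lipschitz, then $L-L_0$ is of lower order, and Girsanov's formula gives absolute continuity in any domain. That argument is unavailable already for H\"older continuous $\bA$.

We show that no hypothesis on $\Omega$ is needed. Under Condition \ref{cond2}, which is strictly weaker than Dini mean oscillation, we prove that for every $\epsilon\in(0,1)$,
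\begin{equation}\label{eq_power}
C_\epsilon^{-1}\sigma^x_\Omega(E)^{1+\epsilon}\le\omega^x_\Omega(E)\le C_\epsilon\,\sigma^x_\Omega(E)^{1-\epsilon}
\end{equation}
for all open subsets $\Omega$ of a fixed ball, all $x\in\Omega$, and all Borel sets $E\subset\partial\Omega$. We also prove that $\omega^x_\Omega-\sigma^x_\Omega\to0$ in total variation at every regular point. The equivalence theorems of \cite{DKK25,DKK2} follow at once. In the plane, $\sigma^x_\Omega$ may be replaced by harmonic measure in isothermal coordinates. One would like to take $\epsilon=0$ in \eqref{eq_power}, but we show that this is false.

Several ingredients of the proof have precedents. We put $L$ in divergence form by means of an adjoint solution and an antisymmetric matrix, as in Avellaneda and Lin \cite{AL}. Estimating a perturbation against the Green's function goes back to \cite{FKP}; for scalar and antisymmetric perturbations, see Feneuil and Poggi \cite{FP}. Our use of the level sets of a positive solution in Section \ref{sec5} is modeled on Cranston and McConnell \cite{CM}. The main new tool is Lemma \ref{lem_key}. It smooths a coefficient at a scale determined by the Green's function itself, rather than by the distance to the boundary, and this removes all dependence on the geometry.

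Section \ref{sec2} lists the results. Section \ref{sec3} contains the hypotheses and their first consequences. In Section \ref{sec4} we estimate $\omega^x_\Omega-\sigma^x_\Omega$ in sets of small diameter. Section \ref{sec5} deduces the main theorems and gives the counterexamples.

\section{Main results}\label{sec2}

We fix $R>0$ and set $\cB=B_{2R}(0)$. The letters $\Omega$ and $U$ denote arbitrary open subsets of $B_R=B_R(0)$. Conditions \ref{cond1} and \ref{cond2} are stated in the next section. They hold under the hypotheses of \cite{DKK25,DKK2}.

\begin{theorem}[Theorem \ref{thm_main}]
Under Conditions \ref{cond1} and \ref{cond2}, the measures $\omega^x_\Omega$ and $\sigma^x_\Omega$ are mutually absolutely continuous. For each $p\in[1,\infty)$, the density $k^x_\Omega=d\omega^x_\Omega/d\sigma^x_\Omega$ and its reciprocal are bounded in $L^p(\sigma^x_\Omega)$ by a constant independent of $\Omega$ and $x$.
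\end{theorem}

\begin{theorem}[Theorem \ref{thm_regular}]
Under Conditions \ref{cond1} and \ref{cond2}, $L$ and the Laplacian have the same regular points. At every regular point $x_0\in\partial\Omega$,
\[
\lim_{\Omega\ni x\to x_0}\ \sup_{f\ \mathrm{Borel},\ \abs f\le1}\ \left|\int f\,d\omega^x_\Omega-\int f\,d\sigma^x_\Omega\right|=0.
\]
\end{theorem}

\begin{theorem}[Theorem \ref{thm_plane}]
If $d=2$, there is a $C^1$ diffeomorphism $\Phi$, depending only on $\bA$, such that both theorems above hold with $\sigma^x_\Omega(E)$ replaced by the harmonic measure of $\Phi(E)$ in $\Phi(\Omega)$ with pole $\Phi(x)$.
\end{theorem}

Proposition \ref{prop_sharp} shows that $p=\infty$ is not allowed, and that neither of the two requirements in Condition \ref{cond2} can be dropped.

\section{Preliminary}\label{sec3}

\subsection{Assumptions on the coefficients}

\begin{condition}\label{cond1}
The matrix $\bA$ is measurable and symmetric, and $\lambda\bI\le\bA\le\lambda^{-1}\bI$ in $\cB$ for some $\lambda\in(0,1]$. Moreover, $c\le0$ and $\norm{\vec b}_{L^{p_0}(\cB)}+\norm c_{L^{p_0/2}(\cB)}\le\Lambda$ for some $p_0\in(d,\infty)$.
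\end{condition}

For a function $f$ on $\cB$ or on $\bR^d$, define
\[
\alpha_f(r)=\sup_{x,\varphi}\left|\int f(x+ry)\varphi(y)\,dy\right|,\qquad
\beta_f(r)=\sup_x\left(\fint_{B_r(x)}\abs{f-\bar f_{x,r}}^2\right)^{1/2}.
\]
Here $B_r(x)$ ranges over the balls contained in the domain of $f$, $\bar f_{x,r}$ is the mean of $f$ on $B_r(x)$, and $\varphi\in C^1_c(B_1)$ satisfies $\int\varphi=0$ and $\abs{D\varphi}\le1$. We have $\alpha_f(r)\le C\alpha_f(s)$ for $r\le s\le2r$ (with $s\le R$ in the case of $\cB$), and likewise for $\beta_f$. Thus dyadic sums of these quantities are controlled by their Dini integrals.

\begin{condition}\label{cond2}
We have $\varrho_\bA(R)<\infty$, where
\[
\varrho_\bA(r):=\int_0^r\alpha_\bA(t)\,\frac{dt}t+\left(\int_0^r\beta_\bA(t)^2\,\frac{dt}t\right)^{1/2}.
\]
\end{condition}

Unless stated otherwise, constants depend only on $d$, $\lambda$, $\Lambda$, $p_0$, $R$, and the function $\varrho_\bA$. We write $\norm\cdot_p$ for the norm of $L^p(\bR^d)$.

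\begin{remark}
Let $m_\bA(r)$ be the $L^1$ mean oscillation used in \cite{DKK25,DKK2}. Since $\bA$ is bounded, $\alpha_\bA+\beta_\bA^2\le Cm_\bA$. Hence Dini mean oscillation implies Condition \ref{cond2}. The converse is false. Let $w(t)=\sum_{k\ge1}k^{-4/3}\cos(2^kt)$, and let $\bA$ be the identity with a small multiple of $w(x_1)+w(x_2)$ added to $a^{11}$. Then $\alpha_\bA(2^{-j})\le Cj^{-4/3}$ and $\beta_\bA(2^{-j})\simeq j^{-5/6}$. But $m_\bA(2^{-j})\simeq j^{-5/6}$ as well, because the $L^1$ and $L^2$ norms of a lacunary series are comparable. Square Dini conditions combined with a cancellation condition were used, for a different purpose, by Maz'ya and McOwen \cite{MM}.
\end{remark}

\subsection{An algebra of coefficients}
Let $\cX$ be the Banach space of $f\in L^{2d}(\bR^d)$ with
\[
[f]:=\int_0^\infty\alpha_f(t)\,\frac{dt}t+\left(\int_0^\infty\beta_f(t)^2\,\frac{dt}t\right)^{1/2}<\infty,
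\]
normed by $\norm f_{2d}+[f]$. The quantity $[f]$ is invariant under translations and dilations. A linear change of variables alters it by a factor controlled by the condition number. The inequalities of Morrey and H\"older give
\[
\alpha_f(r)\le C\beta_f(r)\le C\min(r^{1/2},r^{-1/2})\norm f_{W^{1,2d}(\bR^d)},
\]
so $W^{1,2d}(\bR^d)\subset\cX$.

Fix a radial mollifier $\zeta\in C_c^\infty(B_1)$, and let $\zeta_r=r^{-d}\zeta(\cdot/r)$. For $k\in\bZ$ put
\[
r_k=2^{-k},\qquad f_k=(\zeta_{r_k}-\zeta_{2r_k})*f,\qquad e_k=f-\zeta_{2r_k}*f,
\]
and $\alpha_k=\alpha_f(2r_k)$, $\beta_k=\beta_f(4r_k)$. Directly from the definitions,
\begin{equation}\label{eq_LP}
\norm{f_k}_\infty+r_k\norm{Df_k}_\infty\le C\alpha_k,\qquad
\sup_x\fint_{B_{r_k}(x)}\abs{e_k}^2\le C\beta_k^2,
\end{equation}
and $\sum\alpha_k+(\sum\beta_k^2)^{1/2}\le C[f]$. For $f\in\cX$, the series $\sum f_k$ therefore converges uniformly. Its sum is $f$, since $\norm{\zeta_r*f}_\infty\to0$ as $r\to\infty$. Thus $f$ is continuous and $\norm f_\infty\le C[f]$.

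\begin{lemma}\label{lem_algebra}
For $f,g\in\cX$ and $T=T_{ij}:=D_{ij}\Delta^{-1}$, we have $[fg]\le C[f][g]$ and $[Tf]\le C[f]$, where $C=C(d)$.
\end{lemma}

\begin{proof}
On each ball write $fg=(f-\bar f)(g-\bar g)+\bar fg+\bar gf-\bar f\bar g$. This gives
\[
\alpha_{fg}\le C\beta_f\beta_g+\norm f_\infty\alpha_g+\norm g_\infty\alpha_f.
\]
Also $\beta_{fg}\le\norm f_\infty\beta_g+\norm g_\infty\beta_f$, and the first assertion follows.

For the second, it suffices to show that
\begin{equation}\label{eq_CZ}
\beta_{Tf}(r)\le C\sum_{j\ge1}2^{-j}\beta_f(2^jr),\qquad
\alpha_{Tf}(r)\le C\sum_{j\in\bZ}2^{-\abs j/2}\alpha_f(2^jr).
\end{equation}
By translation and scaling, we consider only the ball $B_1$. Let $\varphi\in L^2(B_1)$ have mean zero and $\norm\varphi_2\le C$. Then $\psi=T\varphi$ satisfies $\norm\psi_2\le C$, $\abs{\psi(y)}\le C\abs y^{-d-1}$ for $\abs y\ge2$, and $\int\psi=0$. Writing $\int\varphi\,Tf=\int(f-\bar f_{0,2})\psi$ and splitting into dyadic annuli gives the first bound in \eqref{eq_CZ}; this is the classical argument of \cite{Peetre}.

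If moreover $\varphi\in C_c^1(B_1)$ and $\abs{D\varphi}\le1$, then $\norm{D\psi}_1\le C$, and we use $\int\varphi\,Tf=\sum_k\int f_k\psi$. When $r_k\ge1$, \eqref{eq_LP} gives $\abs{f_k(y)-f_k(0)}\le C\alpha_k(\abs y/r_k)^{1/2}$, so $\abs{\int f_k\psi}\le Cr_k^{-1/2}\alpha_k$. For $r_k<1$, note that $\zeta-\zeta_2$ is radial with mean zero, hence the divergence of an odd vector field in $C_c^\infty(B_2)$. Thus $f_k=\dv F_k$ with $\abs{F_k}\le Cr_k\alpha_k$, and $\abs{\int f_k\psi}\le Cr_k\alpha_k$. This proves \eqref{eq_CZ}.
\end{proof}

\begin{lemma}\label{lem_cutoff}
Under Conditions \ref{cond1} and \ref{cond2}, $\bA$ has a continuous representative in $\cB$. Fix $\eta\in C_c^\infty(B_2)$ with $0\le\eta\le1$ and $\eta=1$ on $B_1$. For $x_0\in\overline B_R$ and $r\le R/5$,
\[
\mathbf E:=\eta\Big(\frac{\cdot-x_0}r\Big)(\bA-\bA(x_0))\quad\text{satisfies}\quad[\mathbf E]\le C\varrho_\bA(2r).
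\]
\end{lemma}

\begin{proof}
At points $x$ with $B_t(x)\subset\cB$, we have $\abs{(\zeta_{t/2}-\zeta_t)*\bA}+t\abs{D\zeta_t*\bA}\le C\alpha_\bA(t)$. Summing over dyadic $t$ gives continuity, and also
\[
M:=\sup_{B_{4r}(x_0)}\abs{\bA-\bA(x_0)}\le C\varrho_\bA(2r).
\]
For $t\le r$, freezing the cutoff on each ball gives $\alpha_{\mathbf E}(t)\le\alpha_\bA(t)+CMt/r$, and likewise for $\beta$. For $t\ge r$, we have $\alpha_{\mathbf E}(t)+\beta_{\mathbf E}(t)\le CM(r/t)^{d/2}$. Now integrate in $t$.
\end{proof}

After this cutoff and a linear change of variables, local questions reduce to the case where
\begin{equation}\label{eq_small}
\bA\text{ is symmetric on }\bR^d,\qquad\bA-\bI\in\cX,\qquad[\bA-\bI]\le\epsilon_0.
\end{equation}
Here $\epsilon_0=\epsilon_0(d)$ is so small that $\frac12\bI\le\bA\le2\bI$ and the next lemma holds.

\begin{lemma}\label{lem_structure}
Assume \eqref{eq_small}. The following hold with $C=C(d)$.
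\begin{enumerate}[leftmargin=*,label=(\alph*)]
\item There are a function $W$ with $\frac12\le W\le2$ and an antisymmetric matrix $\Psi$ such that $[W-1]+[W^{-1}-1]+[\Psi]\le C[\bA-\bI]$ and
\[
D_i\big((Wa^{ij}+\Psi^{ij})D_ju\big)=Wa^{ij}D_{ij}u\quad\text{for all }u\in W^{2,1}_{\rm loc}.
\]
\item If $v\in W^{1,2}(B_{3r}(x))$ solves $L_0v=F$, then
\[
\norm{Dv}_{L^\infty(B_r(x))}\le Cr^{-1}\norm v_{L^\infty(B_{3r}(x))}+Cr\norm F_{L^\infty(B_{3r}(x))}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf E=\bA-\bI$.

(a) By Lemma \ref{lem_algebra}, a Neumann series solves $w=-T_{ij}((1+w)E^{ij})$ with $[w]\le C[\mathbf E]$. Put $W=1+w$. The bound on $W^{-1}-1$ follows from the geometric series. The matrix $M=W\bA-\bI\in\cX$ satisfies $T_{ij}M^{ij}=0$. Set $\Psi^{ij}=T_{jk}M^{ki}-T_{ik}M^{kj}$. Then $D_i\Psi^{ij}=-D_kM^{kj}$, so $D_i(Wa^{ij}+\Psi^{ij})=0$. Testing this with $\phi D_ju$, where $\phi\in C_c^\infty$, gives the identity.

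(b) By scaling, take $B_r(x)=B_1$ and $\abs v,\abs F\le1$. Since $\norm{\mathbf E}_\infty$ is small, $\norm v_{W^{1,2d}(B_2)}\le C$ by \cite{Meyers}. Let $\Gamma$ be the fundamental solution of $\Delta$ and let $\eta$ be as in Lemma \ref{lem_cutoff}. Then $L_0(\eta v)=\dv H$, where
\[
H=v\bA D\eta+D\Gamma*(\eta F+\bA Dv\cdot D\eta).
\]
Both $vD\eta$ and the convolution are bounded in $W^{1,2d}(\bR^d)$, so $H$ is bounded in $\cX$. The field $Z=D(\eta v)$ solves $Z=D\Delta^{-1}\dv(H-\mathbf EZ)$. The right side is a contraction both in $L^{2d}$ and in $\cX$. Hence $Z\in\cX$ and $\norm Z_\infty\le C$.
\end{proof}

\subsection{Elliptic measures}
Solutions of $Lu=0$ are taken in $W^{2,p_0/2}_{\rm loc}$, which embeds in $W^{1,2}_{\rm loc}\cap C$. We use the standard Perron theory for both operators: the comparison principle holds, continuous data are resolutive, and smooth open sets are regular. For $L_0$, see \cite{LSW,HKM}. For $L$, see \cite[Section 3]{DKK25} and the beginning of \cite[Section 4]{DKK2}. That construction rests on $W^{2,p}$ solvability \cite{Krylov21}, the maximum principle, and the Harnack inequality, for which continuity of $\bA$ suffices.

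The measure $\sigma^x_U$ has mass $1$, and $\omega^x_U$ has mass at most $1$. For a measure $\nu$ we write $\nu(f)=\int f\,d\nu$ and $\norm\nu=\sup_{\abs f\le1}\abs{\nu(f)}$. We need two properties, which we state for $L$ and which hold equally for $L_0$.
\begin{enumerate}[label=(M\arabic*)]
\item If $u\in C(\overline U)$ is a solution in $U$, then $u(x)=\omega^x_U(u)$.
\item If open sets $U_n$ increase to $U$, then $\omega^x_{U_n}\to\omega^x_U$ weakly.
\end{enumerate}
The first is immediate. For the second, let $f\in C(\overline U)$ and $\epsilon>0$. If $v$ is an upper Perron function for $f$ in $U$, then $v+\epsilon$ is one in $U_n$ for large $n$. The same reasoning applies to lower functions, and (M2) follows from resolutivity. Note that $\norm\cdot$ is lower semicontinuous under weak convergence.

\section{Comparison in small open sets}\label{sec4}

In the next two lemmas we assume \eqref{eq_small}, and constants depend only on $d$. The following class will contain our truncated Green potentials.

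\begin{definition}
A function $g\ge0$, $g\not\equiv0$, is \emph{admissible} if it has compact support, $\sqrt g$ is Lipschitz, $L_0g\in L^\infty(\bR^d)$, and $\norm{L_0g}_1\le2$.
\end{definition}

\begin{lemma}\label{lem_smoothing}
Let $g$ be admissible. For $k\in\bZ$ there are locally Lipschitz functions $h_k>0$ such that
\begin{gather}
h_k\simeq h_{k-1},\qquad\abs{Dh_k}\le Ch_k/r_k,\qquad\norm{h_k-g}_1\le Cr_k^2,\label{eq_h1}\\
\abs{h_k-h_{k-1}}+r_k\abs{D(h_k-h_{k-1})}\le Cr_k^2\mu_k,\label{eq_h2}\\
\int_{\{g\le2h_k\}}h_k\abs{D(g/h_k)}^2\le C,\label{eq_h3}
\end{gather}
where $\mu_k(x)=\int r_k^2(r_k+\abs{x-y})^{-d-2}\abs{L_0g(y)}\,dy$.
\end{lemma}

\begin{proof}
The kernel $p_t$ of $e^{tL_0}$ satisfies the Gaussian bounds \cite{Aronson,Davies}
\[
C^{-1}t^{-d/2}e^{-C\abs{x-y}^2/t}\le p_t(x,y),\qquad
p_t(x,y)+t\abs{\partial_tp_t(x,y)}\le Ct^{-d/2}e^{-\abs{x-y}^2/(Ct)}.
\]
By Lemma \ref{lem_structure}(b) with $r=\sqrt t$, the function $\sqrt t\,\abs{D_xp_t}$ has an upper bound of the same form. Define
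\[
h_k=2r_k^4\int_{r_k^2}^\infty t^{-3}e^{tL_0}g\,dt.
\]
For fixed $m,a>0$ we have $\int_{r^2}^\infty t^{-1-m/2}e^{-a\rho^2/t}\,dt\simeq(r+\rho)^{-m}$. Hence the kernel of $g\mapsto h_k$ is comparable to $r_k^4(r_k+\abs{x-y})^{-d-4}$, and its $x$-gradient is at most $C/r_k$ times this. The first two claims in \eqref{eq_h1} follow.

Since $e^{tL_0}g-g=\int_0^te^{sL_0}L_0g\,ds$,
\[
h_k-g=\int_0^\infty\min(1,r_k^4s^{-2})\,e^{sL_0}L_0g\,ds.
\]
This gives the third claim. In the resulting formula for $h_{k-1}-h_k$, the weight vanishes for $s\le r_k^2$ and is at most $16r_k^4s^{-2}$ otherwise. The kernel bounds then give \eqref{eq_h2}.

Finally, $\norm{L_0h_k}_1\le2$. Put $q=g/h_k$. Test $L_0g$ with $q(1+q^2)^{-1/2}$ and $L_0h_k$ with $(1+q^2)^{-1/2}-1$. Both test functions are Lipschitz, compactly supported, and bounded by $1$. Adding the results and using $Dg-qDh_k=h_kDq$, we get
\[
\int(1+q^2)^{-3/2}h_k\,\bA Dq\cdot Dq\le4,
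\]
which implies \eqref{eq_h3}.
\end{proof}

\begin{lemma}\label{lem_key}
Let $g$ be admissible and $f\in\cX$. There is a Lipschitz function $\tilde f$ such that
\[
\norm{\tilde f}_\infty+\norm{\sqrt g\,D\tilde f}_2+\norm{(f-\tilde f)D\sqrt g}_2\le C[f].
\]
\end{lemma}

\begin{proof}
We may assume $[f]>0$. Fix $\chi\in C_c^\infty((\frac12,2))$ with $0\le\chi\le1$ and $\chi(1)=1$. Let $\chi_k=\chi(g/h_k)$ and, for large $N$, set
\[
\tilde f=\sum_{\abs k\le N}(1-\chi_k)f_k.
\]
Thus $f_k$ is discarded where $g$ is close to its average at scale $r_k$. Clearly $\norm{\tilde f}_\infty\le C[f]$.

\smallskip\noindent\textbf{Step 1.}
By \eqref{eq_h3}, $\int g\abs{D\chi_k}^2\le C$. Since $q(1-\chi(q))^2\le C\abs{q-1}$ for all $q\ge0$, \eqref{eq_h1} gives $\int g(1-\chi_k)^2\le Cr_k^2$. Together with \eqref{eq_LP}, these bounds yield
\[
\norm{\sqrt g\,D\tilde f}_2\le C\sum_k\alpha_k\le C[f].
\]

\smallskip\noindent\textbf{Step 2.}
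Let $V_k=\chi_kDh_k/(2\sqrt g)$, with $V_k=0$ where $g=0$. With $q=g/h_k$ we have $D(g-h_k)=h_kDq+(q-1)Dh_k$. Therefore, where $\chi_k\ne0$,
\[
\abs{D(g-h_k)}^2/g\le Ch_k\abs{Dq}^2+Cr_k^{-2}\abs{g-h_k}.
\]
By \eqref{eq_h1} and \eqref{eq_h3}, it follows that
\begin{equation}\label{eq_V}
\norm{\chi_kD\sqrt g-V_k}_2\le C.
\end{equation}
As $N\to\infty$, the difference between $f-\tilde f$ and $\sum_{\abs k\le N}\chi_kf_k$ tends to zero uniformly. Since $D\sqrt g\in L^2$, we obtain
\[
\norm{(f-\tilde f)D\sqrt g}_2\le\Big\|\sum_{\abs k\le N}f_kV_k\Big\|_2+C[f]+o(1).
\]
Put $Z_k=V_k-V_{k-1}$. Because $f_k=e_k-e_{k+1}$,
\[
\sum_{\abs k\le N}f_kV_k=\sum_{\abs k\le N}e_kZ_k+e_{-N}V_{-N-1}-e_{N+1}V_N.
\]
The last two terms tend to zero in $L^2$. For the first of them, use $\abs{V_k}\le C\sqrt g/r_k$. For the second, $\norm{e_{N+1}}_\infty\to0$ while $\norm{V_N}_2$ stays bounded by \eqref{eq_V}.

\smallskip\noindent\textbf{Step 3.}
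It remains to bound $\sum e_kZ_k$. Where $Z_k\neq0$, we have $g\simeq h_k\simeq h_{k-1}$, and so $\abs{\chi_k-\chi_{k-1}}\le C\abs{h_k-h_{k-1}}/g$. Hence \eqref{eq_h1} and \eqref{eq_h2} give, on this set,
\[
\abs{Z_k}\le C\frac{\sqrt g}{r_k}\qquad\text{and}\qquad\abs{Z_k}\le C\frac{r_k\mu_k}{\sqrt g}.
\]
Using the first bound for $Z_j$ and the second for $Z_l$, we find
\[
\abs{Z_j}\abs{Z_l}\le C2^{j-l}\mu_l\qquad(j\le l).
\]
By \eqref{eq_LP} and Fubini's theorem, $\int\mu_l\le C$ and $\int\abs{e_l}^2\mu_l\le C\beta_l^2$. Also $\abs{e_j}\le\abs{e_l}+C\sum_{j\le k<l}\alpha_k$. Consequently,
\begin{align*}
\Big\|\sum_{\abs k\le N}e_kZ_k\Big\|_2^2
&\le C\sum_{j\le l}2^{j-l}\beta_l\Big(\beta_l+\sum_{j\le k<l}\alpha_k\Big)\\
&\le C\sum_l\beta_l^2+C\sum_{k<l}2^{k-l}\alpha_k\beta_l\le C[f]^2.
\end{align*}
Taking $N$ large finishes the proof.
\end{proof}

\begin{proposition}\label{prop_small}
Assume Conditions \ref{cond1} and \ref{cond2}. There are constants $C_1$ and $r_*\in(0,R/5]$ such that, if $x_0\in\overline B_R$, $r\le r_*$, and $x\in U\subset B_r(x_0)$, then
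\[
\norm{\omega^x_U-\sigma^x_U}\le\varrho(r):=C_1\big(\varrho_\bA(2r)+r^{1-d/p_0}\big).
\]
\end{proposition}

\begin{proof}
By (M2), we may assume that $U$ is smooth, and then that it is connected. Let $\epsilon=\varrho_\bA(2r)+r^{1-d/p_0}$, which is small if $r_*$ is small. Replace $\bA$ by $\bA(x_0)+\mathbf E$, with $\mathbf E$ from Lemma \ref{lem_cutoff}; this changes nothing in $U$. After a linear change of variables, \eqref{eq_small} holds, $[\bA-\bI]\le C\epsilon$, and $U$ has diameter at most $Cr$.

Let $f\in C(\partial U)$ with $\abs f\le1$. Let $u,v\in C(\overline U)$ solve $Lu=0$ and $L_0v=0$ with boundary values $f$. Then $\abs u\le1$, and we must show that $\abs{u-v}\le C\epsilon$.

\smallskip\noindent\textbf{Step 1.}
We claim that
\begin{equation}\label{eq_claim}
\left|\int u\,L_0g\right|\le C\epsilon\quad\text{for every admissible $g$ supported in }U.
\end{equation}
Let $z\in W^{1,2}_0(U)$ solve $L_0z=\abs{\vec b}^2+\abs c$. Since $p_0/2>d/2$, we have $\abs z\le Cr^{2-2d/p_0}$ by \cite{Stampacchia}. Therefore
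\begin{equation}\label{eq_lower}
\int g(\abs{\vec b}^2+\abs c)=\int z\,L_0g\le C\epsilon^2.
\end{equation}

Take $W$ and $\Psi$ from Lemma \ref{lem_structure}. Set $F=(W\bA+\Psi)Du$, $w=W^{-1}-1$, and $\Xi=W^{-1}\Psi$. Then $[w]+[\Xi]\le C\epsilon$, and
\[
\dv F=-W(\vec b\cdot Du+cu),\qquad\bA Du=(1+w)F-\Xi Du.
\]
Apply Lemma \ref{lem_key} to $w$ and to the entries of $\Xi$ above the diagonal. We obtain $\tilde w$ and an antisymmetric $\tilde\Xi$ such that $X=\abs{D\tilde w}+\abs{D\tilde\Xi}$ and $Y=\abs{w-\tilde w}+\abs{\Xi-\tilde\Xi}$ satisfy
\begin{equation}\label{eq_XY}
\norm Y_\infty+\norm{\sqrt g\,X}_2+\norm{YD\sqrt g}_2\le C\epsilon.
\end{equation}
By antisymmetry,
\[
\dv\big((1+\tilde w)F-\tilde\Xi Du\big)=(1+\tilde w)\dv F+D\tilde w\cdot F-D_i\tilde\Xi^{ij}D_ju.
\]
The field on the left differs from $\bA Du$ by at most $CY\abs{Du}$. So for bounded $\phi\in W^{1,2}$ with compact support in $U$,
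\[
\left|\int\bA Du\cdot D\phi\right|\le C\int\abs\phi\big((\abs{\vec b}+X)\abs{Du}+\abs c\big)+C\int Y\abs{Du}\abs{D\phi}.
\]
We take $\phi=g$ and $\phi=gu$. In both cases $\abs\phi\le g$ and $\abs{D\phi}\le2\sqrt g\,\abs{D\sqrt g}+g\abs{Du}$. Put $\mathcal E=\int g\abs{Du}^2<\infty$. By \eqref{eq_lower} and \eqref{eq_XY},
\begin{equation}\label{eq_energy}
\left|\int\bA Du\cdot Dg\right|+\left|\int\bA Du\cdot D(gu)\right|\le C\epsilon(1+\mathcal E).
\end{equation}
On the other hand,
\[
\int\bA Du\cdot D(gu)=\int g\,\bA Du\cdot Du-\frac12\int u^2L_0g\ge\frac12\mathcal E-1.
\]
For small $\epsilon$ this forces $\mathcal E\le C$. Then \eqref{eq_energy} gives \eqref{eq_claim}.

\smallskip\noindent\textbf{Step 2.}
Let $0\le\varphi\in C_c^\infty(U)$ with $\int\varphi=1$, and let $G\in W^{1,2}_0(U)$ solve $L_0G=-\varphi$. Then $G$ is positive and locally Lipschitz in $U$, and it vanishes continuously on $\partial U$. Choose a smooth convex function $\Theta$ with $\Theta=0$ on $(-\infty,1]$ and $\Theta'=1$ on $[2,\infty)$. Since $\Theta\ge0$ and $\Theta''$ is bounded, $\sqrt\Theta$ is Lipschitz. For small $\delta>0$, the function $g=\delta\,\Theta(G/\delta)$ has compact support in $U$, and
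\[
L_0g=-\varphi+\nu_\delta,\qquad\nu_\delta=\delta^{-1}\Theta''(G/\delta)\,\bA DG\cdot DG\ge0.
\]
As $\int L_0g=0$, we have $\int\nu_\delta=1$. Hence $g$ is admissible. Since $\int vL_0g=0$, \eqref{eq_claim} yields
\[
\left|\int(u-v)\varphi\right|\le C\epsilon+\sup_{\{G\le2\delta\}}\abs{u-v}.
\]
The last term tends to zero with $\delta$, because $u=v$ on $\partial U$. As $\varphi$ is arbitrary, $\abs{u-v}\le C\epsilon$.
\end{proof}

\section{Comparison in arbitrary open sets and applications}\label{sec5}

Except in Proposition \ref{prop_sharp}, we assume Conditions \ref{cond1} and \ref{cond2}. The pair $(P,Q)$ stands for either $(\omega,\sigma)$ or $(\sigma,\omega)$. We first extend Proposition \ref{prop_small} to sets of small volume, and then prove a weak comparison for all sets.

\begin{lemma}\label{lem_local}
Let $x_0\in\overline B_R$, $r\le r_*$, and $x\in U':=U\cap B_r(x_0)$. Then
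\begin{equation}\label{eq_local}
\norm{\omega^x_U-\sigma^x_U}\le\varrho(r)+2\sigma^x_{U'}(\partial B_r(x_0)).
\end{equation}
Moreover, $\norm{\omega^x_U-\sigma^x_U}\le\varrho(r)+Cr^{-1}\abs U^{1/d}$ for all $x\in U$.
\end{lemma}

\begin{proof}
Suppose first that $U$ is smooth. Let $u$ and $v$ solve $Lu=0$ and $L_0v=0$ in $U$ with the same continuous data, bounded by $1$. By (M1),
\[
u(x)-v(x)=(\omega^x_{U'}-\sigma^x_{U'})(u)+\sigma^x_{U'}(u-v).
\]
Since $u=v$ on $\partial U$, Proposition \ref{prop_small} gives \eqref{eq_local}. For general $U$, take smooth $U_n\uparrow U$ and apply (M2) to $U_n$ and to $U_n\cap B_r(x_0)$, noting that $\partial B_r(x_0)$ is closed.

Now take $x_0=x$ and $q(y)=\abs{y-x}^2$. For smooth $U''\Subset U'$, the function $z(y)=\sigma^y_{U''}(q)-q(y)$ lies in $W^{1,2}_0(U'')$ and solves $L_0z=-\dv(\bA Dq)$. Stampacchia's estimate \cite{Stampacchia} gives
\[
\abs z\le C\abs{U''}^{1/d}\sup_{U''}\abs{\bA Dq}\le Cr\abs U^{1/d}.
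\]
Letting $U''\uparrow U'$, we get $r^2\sigma^x_{U'}(\partial B_r(x))\le\sigma^x_{U'}(q)\le Cr\abs U^{1/d}$.
\end{proof}

\begin{lemma}\label{lem_gap}
There is $\kappa>0$ such that $P^x_U(f)\le Q^x_U(f)+1-\kappa$ for all $U$, all $x\in U$, and all Borel $f$ with $0\le f\le1$.
\end{lemma}

\begin{proof}
By approximation, we may assume that $U$ is smooth and $f$ is continuous. Let $u(x)=P^x_U(f)$, $v(x)=Q^x_U(f)$, and $z=1-u+v$. Then $z\ge0$ in $U$ and $z=1$ on $\partial U$. We must show that $z\ge\kappa$.

For $x\in U$ and $r\le r_*$, put $U'=U\cap B_r(x)$ and $S=\partial U\cup\{y\in\overline U:y_1\ge x_1+r/2\}$. Let $\phi$ solve $L_0\phi=0$ in $B_r(x)$ with boundary values $(2(y_1-x_1)/r-1)_+$. The boundary H\"older estimate and the Harnack inequality give $\phi(x)\ge2c_0$, where $c_0=c_0(d,\lambda)>0$. Since $\phi\le1$, and $\phi=0$ on $\partial U'\setminus S$, (M1) gives $\sigma^x_{U'}(S)\ge2c_0$.

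Fix $r$ with $\varrho(r)\le c_0$, and let $\nu$ be the minimum of the measures $P^x_{U'}$ and $Q^x_{U'}$. Proposition \ref{prop_small} gives $\nu(S)\ge c_0$. By (M1), $u(x)\le\nu(u)+1-\nu(1)$ and $v(x)\ge\nu(v)$. Thus
\[
z(x)\ge\nu(z)\ge c_0\inf_Sz.
\]
Iterating $n=\lceil4R/r\rceil+1$ times, we obtain $z\ge c_0^n=:\kappa$.
\end{proof}

\begin{theorem}\label{thm_main}
For $x\in\Omega$, the measures $\omega^x_\Omega$ and $\sigma^x_\Omega$ are mutually absolutely continuous and satisfy \eqref{eq_power}. For $1\le p<\infty$, the density $k^x_\Omega=d\omega^x_\Omega/d\sigma^x_\Omega$ satisfies
\[
\int\big((k^x_\Omega)^p+(k^x_\Omega)^{-p}\big)\,d\sigma^x_\Omega\le C_p.
\]
The constants $C_\epsilon$ and $C_p$ do not depend on $\Omega$ or $x$.
\end{theorem}

\begin{proof}
Fix $\theta\in(0,1)$. We will show that, for bounded Borel $f\ge0$,
\begin{equation}\label{eq_theta}
P^x_\Omega(f^\theta)\le C_\theta\,Q^x_\Omega(f)^\theta.
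\end{equation}
Indicator functions then give \eqref{eq_power} and absolute continuity. Next let $k=dP^x_\Omega/dQ^x_\Omega$, $p=1/(1-\theta)$, and $f=\min(k,n)^p$. Then $Q^x_\Omega(f)\le P^x_\Omega(f^\theta)$, so \eqref{eq_theta} gives $Q^x_\Omega(k^p)\le C_\theta^p$ as $n\to\infty$. The two choices of $(P,Q)$ thus bound all positive and negative moments of $k^x_\Omega$.

By (M2) and approximation, it suffices to prove \eqref{eq_theta} for smooth $\Omega$ and continuous $f>0$. Let $u(x)=Q^x_\Omega(f)$ and $v(x)=P^x_\Omega(f^\theta)$. These functions are continuous on $\overline\Omega$, and $v=u^\theta$ on $\partial\Omega$. By Lemma \ref{lem_gap} both measures have mass at least $\kappa$, so $\min u>0$.

Choose $K\ge2/\kappa$ with $K^{1-\theta}\ge4$. By Lemma \ref{lem_local}, there is $\delta>0$ such that $\norm{P^x_U-Q^x_U}\le1/K$ whenever $\abs U\le\delta$. For $j\in\bZ$, put
\[
U_j=\{y\in\Omega:K^{j-1}<u(y)<K^{j+1}\}.
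\]
Call $j$ \emph{good} if $\abs{U_j}\le\delta$. Since $\sum\abs{U_j}\le2\abs{B_R}$, at most $n_0=2\abs{B_R}/\delta$ indices are not good. Define
\[
M_j=\max\Big(K^{(j+2)\theta},\ \sup\{v(y):y\in\overline\Omega,\ u(y)\le K^j\}\Big),\qquad t_j=M_j-M_{j-1}\ge0.
\]
Note that $M_j=K^{(j+2)\theta}$ when $\abs j$ is large.

Suppose $t_j>K^{(j+2)\theta}$. Then $M_j=v(x)$ at some $x$ with $K^{j-1}<u(x)\le K^j$. Since $v(x)>u(x)^\theta$, this point is not on $\partial\Omega$, so $x\in U_j$. Let $E=\partial U_j\cap\{u=K^{j+1}\}$ and $\tau=P^x_{U_j}(E)$. On $E$ we have $v\le M_{j+1}$. At any other point of $\partial U_j$, either $u=K^{j-1}$, or the point is on $\partial\Omega$ and $v\le K^{(j+1)\theta}$. In both cases $v\le M_{j-1}$. Hence (M1) gives $M_j\le M_{j-1}+\tau(M_{j+1}-M_{j-1})$, that is,
\[
(1-\tau)t_j\le\tau\,t_{j+1}.
\]
Applying (M1) to $u$ gives $Q^x_{U_j}(E)\le1/K$. So $\tau\le1-\kappa/2$ by Lemma \ref{lem_gap}, and $t_j\le Kt_{j+1}$. If $j$ is good, then $\tau\le2/K\le1/2$, and $t_j\le(4/K)t_{j+1}\le K^{-\theta}t_{j+1}$.

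Therefore $s_j=K^{-(j+2)\theta}t_j$ satisfies $s_j\le\max(1,K^2s_{j+1})$ for all $j$, and $s_j\le\max(1,s_{j+1})$ for good $j$. Since $s_j\le1$ for large $j$, downward induction gives $s_j\le K^{2n_0}$ for all $j$. Thus $M_j=\sum_{i\le j}t_i\le C_\theta K^{j\theta}$ for all $j$, which implies $v\le C_\theta u^\theta$ after enlarging $C_\theta$. This is \eqref{eq_theta}.
\end{proof}

\begin{theorem}\label{thm_regular}
The operator $L$ and the Laplacian have the same regular points on $\partial\Omega$. If $x_0$ is such a point and $1\le p<\infty$, then
\[
\lim_{\Omega\ni x\to x_0}\int\abs{k^x_\Omega-1}^p\,d\sigma^x_\Omega=0.
\]
In particular, $\norm{\omega^x_\Omega-\sigma^x_\Omega}\to0$ as $x\to x_0$.
\end{theorem}

\begin{proof}
The regular points of $L_0$ are those of the Laplacian \cite{LSW,HKM}. If $x_0$ is regular for $L$, then $\omega^x_\Omega(\partial\Omega\setminus B_r(x_0))\to0$ for each $r>0$. By \eqref{eq_power}, the probability measures $\sigma^x_\Omega$ have the same property. So $x_0$ is regular for $L_0$.

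Conversely, let $x_0$ be regular for $L_0$. It is then regular for $L_0$ in $\Omega\cap B_r(x_0)$ as well. So the last term in \eqref{eq_local}, with $U=\Omega$, tends to zero as $x\to x_0$. Letting $r\to0$, we get $\norm{\omega^x_\Omega-\sigma^x_\Omega}\to0$. Hence $x_0$ is regular for $L$, and the limit holds for $p=1$. Interpolation with Theorem \ref{thm_main} gives it for all finite $p$.
\end{proof}

We now specialize to the plane. Quasiconformal maps were used in the same way for divergence form operators of determinant one in \cite{Guillen}. Part (ii) below refines the pointwise H\"older estimate of \cite{DKK2}, where the exponent is not specified.

\begin{theorem}\label{thm_plane}
Let $d=2$.
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item There is a homeomorphism $\Phi$ of $\bR^2$, depending only on $\bA$, which is a $C^1$ diffeomorphism near $\overline B_R$ and has the following property. Theorems \ref{thm_main} and \ref{thm_regular} hold with $\sigma^x_\Omega(E)$ replaced by the harmonic measure of $\Phi(E)$ in $\Phi(\Omega)$ with pole $\Phi(x)$.
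\item Let $c\equiv0$, and suppose that the component of $\bR^2\setminus\Omega$ containing $x_0\in\partial\Omega$ is not a single point. If $f\in C(\partial\Omega)$ is H\"older continuous at $x_0$ with exponent $\gamma<1/2$, then so is the solution $x\mapsto\omega^x_\Omega(f)$, with the same exponent.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) For a smooth function $F$, Taylor expansion at $\bar\bA_{x,r}$ gives $\alpha_{F(\bA)}\le C(\alpha_\bA+\beta_\bA^2)$ and $\beta_{F(\bA)}\le C\beta_\bA$. Hence $(\det\bA)^{-1/2}L$ satisfies Conditions \ref{cond1} and \ref{cond2}. It has the same elliptic measures as $L$, so we may assume $\det\bA=1$. Let $\Phi$ be a quasiconformal homeomorphism of the plane with Beltrami coefficient
\[
\mu=\frac{a^{22}-a^{11}-2ia^{12}}{a^{11}+a^{22}+2\sqrt{\det\bA}}\ \text{ in }\cB,\qquad\mu=0\ \text{ elsewhere};
\]
see \cite{AIM}. Then $D\Phi\,\bA\,D\Phi^T=(\det D\Phi)\bI$ in $\cB$. So $L_0v=0$ exactly when $v\circ\Phi^{-1}$ is harmonic, and $\sigma^x_\Omega$ is the pullback of harmonic measure.

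It remains to check the regularity of $\Phi$ near $x_0\in\overline B_R$. Localize by Lemma \ref{lem_cutoff} and a linear change of variables, so that $[\bA-\bI]$ is as small as we wish. The new $\mu$ is a convergent power series in the entries of $\bA-\bI$ without constant term, so $[\mu]$ is small. The principal solution $\phi$ of the localized Beltrami equation satisfies $\phi_{\bar z}=\sum_{n\ge0}(\mu\mathcal S)^n\mu$ and $\phi_z=1+\mathcal S\phi_{\bar z}$. Here the Beurling transform $\mathcal S$ is a linear combination of the $T_{ij}$. By Lemma \ref{lem_algebra}, $D\phi$ is continuous and close to $\bI$. Near $x_0$, in the new coordinates, $\Phi\circ\phi^{-1}$ is conformal. Thus $\Phi$ is a $C^1$ diffeomorphism there.

(ii) Since $\Phi$ is bi-Lipschitz on $\overline B_R$, Beurling's projection theorem \cite{GM} and part (i) give, for every $\theta\in(0,1)$,
\[
\omega^x_\Omega(\partial\Omega\setminus B_r(x_0))\le C(\abs{x-x_0}/r)^{\theta/2}.
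\]
Here $C$ also depends on $\theta$ and on the size of the component. Take $\theta>2\gamma$ and integrate in $r$ to get $\int\abs{y-x_0}^\gamma\,d\omega^x_\Omega(y)\le C\abs{x-x_0}^\gamma$. Since $\omega^x_\Omega$ has mass one, the claim follows.
\end{proof}

\begin{remark}
By (i), statements about null sets of planar harmonic measure pass to $L$ if they are bi-Lipschitz invariant. For example, inside a rectifiable Jordan curve, $\omega^x_\Omega$ and arc length have the same null sets, by the theorem of F. and M. Riesz \cite{GM}. The map $\Phi$ cannot be omitted even for constant $\bA$: a linear map changes the angle of a sector, and with it the power decay of harmonic measure at the vertex.
\end{remark}

We finish with the counterexamples. The first radial example in part (ii) is classical; see \cite{GS,Miller}.

\begin{proposition}\label{prop_sharp}
Let $d=2$.
\begin{enumerate}[leftmargin=*,label=(\roman*)]
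\item There are a smooth field $\vec b$ and a bounded simply connected domain $\Omega$ such that, for $L=\Delta+\vec b\cdot D$, neither $k^x_\Omega$ nor $1/k^x_\Omega$ is essentially bounded.
\item For each of the two integrals in Condition \ref{cond2}, there is a continuous, uniformly elliptic $\bA$ for which that integral is finite, but Theorems \ref{thm_main} and \ref{thm_regular} fail for $L=a^{ij}D_{ij}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Write points as $e^{s+i\vartheta}$. On the annulus $\abs s\le1$, the multivalued function $h=e^\vartheta\cos s$ is positive and harmonic. The field $\vec b=2Dh/h$ is single valued there, and we extend it smoothly. Let
\[
\Omega=\{e^{s+i\vartheta}:\vartheta\in\bR,\ \tanh\vartheta<s<\tanh(\vartheta+1)\}.
\]
Its boundary consists of two spirals and the circles $\abs s=1$. The functions $\vartheta$ and $h$ are single valued and continuous on $\overline\Omega$ away from these circles, and $Lu=h^{-1}\Delta(hu)$ in $\Omega$. So in $\Omega_n=\Omega\cap\{\abs\vartheta<n\}$ we have $\omega^x_{\Omega_n}(f)=\sigma^x_{\Omega_n}(hf)/h(x)$. Apply (M2) to functions $f\in C(\overline\Omega)$ that vanish near the circles. It follows that $k^x_\Omega=h/h(x)$ on the spirals. Each of their subarcs has positive harmonic measure, and $\vartheta$ takes all real values on them. This proves (i).

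(ii) Let $R=e^{-4}$, $\Omega=B_R\setminus\{0\}$, $r=\abs x$, and $\Pi=x\otimes x/r^2$. Take $\bA=a_1(r)\Pi+a_2(r)(\bI-\Pi)$. There is a radial solution with
\[
u'(r)=\frac1r\exp\int_r^R\Big(\frac{a_2}{a_1}-1\Big)\frac{dt}t.
\]
Suppose $u'$ is integrable at $0$. Then (M1) gives $\omega^x_\Omega(\{0\})\to1$ as $x\to0$, so the origin is regular for $L$. But it is irregular for the Laplacian, and $\sigma^x_\Omega(\{0\})=0$ because a point has zero capacity. It is therefore enough to arrange that $ru'(r)\le C\log^{-2}(1/r)$.

This holds for $a_1=1$ and $a_2=1-2/\log(1/r)$. In that case $\beta_\bA(t)\le C/\log(1/t)$, so the second integral in Condition \ref{cond2} is finite.

For the other example, take $a_1=1+m$ and $a_2=1+2m$, where
\[
m(r)=\sum_{n\ge5}2^{2-n}\eta_n(r)\sin(N_nr).
\]
Here $0\le\eta_n\le1$ is smooth, is supported where $4^n<\log(1/r)<4^{n+1}$, and satisfies $\int\eta_n^2\,dt/t\ge4^n$. We have $a_2/a_1-1\le m-m^2/2$. If $N_n$ grows fast enough, the oscillating terms of $m-m^2/2$ contribute a bounded amount to the integral defining $u'$. The remaining terms are $-4^{1-n}\eta_n^2$. Hence, for $4^n\le\log(1/r)\le4^{n+1}$,
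\[
ru'(r)\le Ce^{-4n}\le C\log^{-2}(1/r).
\]
Finally, $\bA-\bI=\sum2^{2-n}F_n$ with $F_n=\eta_n\sin(N_nr)(2\bI-\Pi)$. For large $N_n$, the gradient bound gives $\alpha_{F_n}(t)\le CN_nt$. A radial integration by parts gives $\alpha_{F_n}(t)\le C(N_nt)^{-1}+C_n/N_n$, with $C_n$ independent of $N_n$. So $\int_0^R\alpha_{F_n}\,dt/t\le C$ when $N_n$ is large, and the first integral in Condition \ref{cond2} is finite.
\end{proof}

\end{document}
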